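\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\HD}{\dim_{\mathrm H}}
\newcommand{\Wint}{W^{\mathrm{int}}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Rational points on and near missing-digit fractals]{Rational points on and near missing-digit fractals, and Mahler's questions for the standard height}
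\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^d$ be a missing-digit fractal of Hausdorff dimension $\delta$, and let $m$ be the largest dimension of a convex subset of $K$. We prove that if $\delta\geq1$, then $K$ contains $T^{\max(\delta,m+1)+o(1)}$ rational points of height at most $T$. The upper bound holds for every $\delta$, and it holds, with a loss in the exponent that vanishes as $v\to\infty$, for the rational points within $T^{-v}$ of $K$. We deduce Jarn\'ik-type theorems for intrinsic approximation with respect to the standard height, including complete ones for the Sierpi\'nski triangle and the Menger sponge. On the line, the $v$-approximable points of any missing-digit Cantor set have dimension at most $(1+o(1))/v$. The classical bound is $2\delta/v$, and Bugeaud and Durand predict $\delta/v$.
\end{abstract}

\maketitle

\section{Introduction}

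This paper asks how many rational points a fractal can contain, or come very close to, and what the answer means for Diophantine approximation. We begin informally. Precise definitions are given in Sections \ref{sec:main} and \ref{sec:approx}.

The unit interval contains about $T^2$ fractions of denominator at most $T$. This count lies behind the exponent $2$ in Dirichlet's theorem. It also lies behind the theorem of Jarn\'ik and Besicovitch, by which the numbers within $q^{-v}$ of infinitely many fractions $p/q$ form a set of Hausdorff dimension $2/v$ when $v\geq2$. In 1984, Mahler \cite{Mahler} asked how well the points of the Cantor set can be approximated, first by rationals inside the set and second by rationals outside it. For both questions, the main obstacle is the corresponding count.

Broderick, Fishman and Reich \cite{BFR} proved a Dirichlet-type theorem for the first question. Their proof measures a rational by its \emph{symbolic} height, the denominator that one reads off from its periodic expansion before cancelling common factors. For that height the theory is well developed \cite{FS,TWW}. In particular, Fishman, Merrill and Simmons \cite{FMS} used de Bruijn sequences to show that the Dirichlet function of \cite{BFR} is optimal. As they point out, this leaves the analogous problem for the \emph{standard} height, the reduced denominator. The difficulty is that a point with a very long period might have a small denominator, and one must show that this is rare.

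On a missing-digit set of dimension $\delta$, spacing alone bounds the number of rational points of height at most $T$ by $O(T^{\min(2\delta,1+\delta)})$; cf.\ \cite{RSTW,Schleischitz}. On the line, the exponent $\delta$ was conjectured in \cite{BFR} for the middle-third set. Chow, Varj\'u and Yu \cite{CVY} extended the conjecture to all digit sets, as a fractal analogue of Serre's dimension growth conjecture, and proved the bound $O(T^{2\delta-\varrho})$, with some $\varrho>0$, for most sets with one missing digit. Daviaud \cite{Daviaud} has studied heights with a bounded number of prime factors. For Mahler's second question one needs to count the rationals \emph{near} the set. Here much is known when $v$ is close to the Dirichlet exponent, and little when $v$ is large; see Section \ref{sec:survey}.

Our main result, Theorem \ref{thm:main}, determines the growth exponent of the rational points on every missing-digit fractal of dimension at least $1$, in every base and every ambient dimension. It also shows that admitting nearby rational points changes this exponent arbitrarily little. There are three consequences.
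\begin{itemize}
\item If $\delta\geq1$ and the fractal has no convex subset of dimension greater than $\delta-1$, then the intrinsically $v$-approximable points have dimension $\delta/v$ for all $v\geq1$. So the exponent in the intrinsic Dirichlet theorem is optimal for the standard height (Theorem \ref{thm:jarnik}).
\item For the Sierpi\'nski triangle the same exponent is optimal, but the dimension follows a different law, which we determine completely (Theorem \ref{thm:triangle}).
\item If all rational points are allowed as approximants, we find the asymptotic behavior of the dimension as $v\to\infty$ whenever $\delta\geq1$. For Cantor sets on the line we place it between $\delta/v$ and $(1+o(1))/v$ (Theorem \ref{thm:jarnik}).
\end{itemize}
We stress two limitations. When $\delta<1$, our method stops at the exponent $1$ and does not reach the conjectured exponent $\delta$; on the line it improves on earlier bounds only if $\delta>1/2$. Also, our results concern powers of the height, and say nothing about logarithmic factors.

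The proof has two parts. Call a fraction $p/q$ \emph{biased} if the first $L\log q$ points of its orbit under multiplication by the base are poorly distributed. We first show that, for large $L$, an average denominator has at most $q^\eps$ biased numerators. We then show that if a denominator carries many points near the fractal, then sums of shifted copies of these points supply many biased numerators.

\section{Missing-digit sets and their rational points}
\label{sec:main}

Fix integers $b\geq2$ and $d\geq1$, and a set $D\subset\{0,\ldots,b-1\}^d$ with $2\leq\#D<b^d$. The corresponding \emph{missing-digit set} is
\[
K=\Big\{\sum_{i=1}^\infty\omega_ib^{-i}:\omega_i\in D\Big\}\subset[0,1]^d .
\]
Its Hausdorff dimension is $\delta=\log\#D/\log b$. We write $m$ for the largest dimension of a convex subset of $K$. Thus $0\leq m\leq\delta<d$, and $m=0$ exactly when $K$ contains no line segment.

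The \emph{height} $\hgt(r)$ of a point $r\in\Q^d$ is the least common denominator of its coordinates. Distances are measured in the maximum norm. For $0<v\leq\infty$ and $T\geq2$, let
\[
N_K(T,v)=\#\{(\mathbf p,q)\in\Z^d\times\Z:1\leq q\leq T,\ \dist(\mathbf p/q,K)\leq T^{-v}\}.
\]
For $v=\infty$, the condition is that $\mathbf p/q\in K$.

\begin{theorem}
\label{thm:main}
Let $K$ be a missing-digit set, and let
\[
\sigma=\max(\delta,m+1).
\]
For every $\eps>0$ there exists $v<\infty$ such that, for large $T$,
\[
T^\sigma\ll N_K(T,\infty)\leq N_K(T,v)\ll T^{\sigma+\eps}.
\]
If $\delta\geq1$, the lower bound remains true when each point is counted only once, so that
\[
\#\{r\in K\cap\Q^d:\hgt(r)\leq T\}=T^{\sigma+o(1)}.
\]
If $m=d-1$, and in particular if $d=1$, the upper bound holds for every large $v$ with $\eps=O(1/\log v)$.
\end{theorem}

\noindent The table lists some familiar cases; $C$ denotes the middle-third Cantor set.
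\[
\begin{array}{l|c|c|c}
K&\delta&m&\sigma\\ \hline
C\times C&\log_34&0&\log_34\\
\text{Sierpi\'nski triangle}&\log_23&1&2\\
\text{Sierpi\'nski carpet}&\log_38&1&2\\
\text{Menger sponge}&\log_320&1&\log_320
\end{array}
\]
The sponge has no convex subset of dimension $2$ because each of its three coordinate projections is a carpet. When $\delta<1$ we have $\sigma=1$. This is the true exponent for pairs $(\mathbf p,q)$, since a single rational point has $\gg T$ representations.

\section{Preliminaries}

From now on, logarithms and Shannon entropies $H(\cdot)$ are taken in base $b$ unless another base is indicated. We write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and we apply $\floor{\cdot}$ to vectors coordinatewise. Let $F$ be the image of $K$ in $\T^d$. It is closed and satisfies $bF\subset F$, and its $b^{-t}$-neighborhood meets $O(b^{\delta t})$ of the $b$-adic cubes of side $b^{-t}$.

\begin{lemma}
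\label{lem:coset}
The number $m$ is the largest dimension of a subtorus of $\T^d$ that has a coset contained in $F$.
\end{lemma}

\begin{proof}
If $K+\Z^d$ contains an affine subspace, then by Baire's theorem some integer translate of $K$ contains a relatively open subset of it. Conversely, suppose that $K$ contains a neighborhood of $z_0$ in $z_0+U$, where $U$ is a linear subspace. Let $z$ be a limit point of $(b^jz_0)$ in $\T^d$. Since $F$ is closed and invariant, it contains $z+\overline U$, where the closure $\overline U$ of the image of $U$ is a subtorus of dimension at least $\dim U$.
\end{proof}

\begin{lemma}
\label{lem:fourier}
There exist a finite set $\Xi\subset\Z^d$ and $c_0\in(0,1)$ with the following property. For every probability measure $\nu$ supported within distance $c_0$ of $F$, there are $d-m$ linearly independent vectors $\xi\in\Xi$ with $|\widehat\nu(\xi)|\geq c_0$.
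\end{lemma}

\begin{proof}
If not, take counterexamples $\nu_i$ for $\Xi=\Z^d\cap[-i,i]^d$ and $c_0=1/i$, and let $\nu$ be a weak limit point. Then $\nu$ is supported on $F$, and the vectors $\xi$ with $\widehat\nu(\xi)\neq0$ span a space of dimension less than $d-m$. Hence $\nu$ is invariant under translation by a subtorus of dimension greater than $m$. So is its support, contrary to Lemma \ref{lem:coset}.
\end{proof}

The next lemma is a form of the ``pinning lemma'' of Montanari \cite{Montanari} and of Raghavendra and Tan \cite{RT}. For complex random variables, $\Cov(f,g)=\E f\overline g-\E f\,\overline{\E g}$. Finite sets carry the uniform measure.

\begin{lemma}
\label{lem:pin}
For every $\theta\in(0,1)$ there exists $\kappa>0$ such that the following holds. Let $(f_i)$ be a finite family of functions of modulus at most $1$ on a nonempty finite set $A$. Then there is $B\subset A$ with $\#B\geq\kappa\#A$ on which $\E_{i,i'}|\Cov(f_i,f_{i'})|\leq\theta$.
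\end{lemma}

\begin{proof}
Let $\Phi(B)=\E_i|\E_Bf_i|^2\in[0,1]$. Suppose that the inequality fails on $B$, and choose $i'$ with $\E_i|\Cov(f_i,f_{i'})|>\theta$. Let $\mathcal P$ be a partition of $B$ into at most $M=M(\theta)$ parts, on each of which $f_{i'}$ varies by at most $\theta/4$. Put $g_i=\E(f_i\mid\mathcal P)-\E f_i$. Replacing $f_{i'}$ by $\E(f_{i'}\mid\mathcal P)$ shows that
\[
|\Cov(f_i,f_{i'})|\leq\E|g_i|+\theta/2 .
\]
So $\E_i\E|g_i|^2\geq\theta^2/4$. This says that the mean of $\Phi$ over the parts, weighted by size, is at least $\Phi(B)+\theta^2/4$. The parts of relative size less than $\theta^2/(8M)$ contribute at most $\theta^2/8$ to that mean. Hence some part of relative size at least $\theta^2/(8M)$ has $\Phi\geq\Phi(B)+\theta^2/8$. Starting from $A$, this step can be repeated at most $8/\theta^2$ times.
\end{proof}

We also need to know that sums of independent variables gain entropy at every scale where the summands fluctuate. This principle is due to Lindenstrauss, Meiri and Peres \cite{LMP}. The next two lemmas follow Hochman's approach to it \cite{Hochman}, through variances and the Berry--Esseen theorem.

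Let $X$ be a random point of $[0,1)^d$. For integers $t\geq0$ and $\ell\geq1$, and for $\xi\in\Z^d$, put
\[
H_t=H(\floor{b^tX}),\qquad h_t=\frac{H_{t+\ell}-H_t}{\ell},\qquad
V_t(\xi)=\E\Var\big(b^t\xi\cdot X\bigm|\floor{b^tX}\big).
\]
Note that $0\leq h_t\leq d$. If $X$ is uniform on a set $B\subset q^{-1}\Z^d$ with $q\leq b^n$, then $H_t=\log\#B$ for $t\geq n$. Telescoping then gives
\begin{equation}
\label{eq:telescope}
\log\#B\leq H_\tau+\sum_{t=\tau}^{n-1}h_t+d\ell\qquad(0\leq\tau\leq n).
\end{equation}

\begin{lemma}
\label{lem:variance}
Let $\Xi\subset\Z^d$ be finite and let $\eps>0$. For every sufficiently large $\ell$ there exists $\eta>0$ such that the following holds for all $X$ and $t$. If $V_t(\xi)<\eta$ for $k$ linearly independent vectors $\xi\in\Xi$, then $h_t<d-k+\eps$.
\end{lemma}

\begin{proof}
By Chebyshev's inequality, outside an event of probability at most $d\eta b^{2\ell}$, each of the $k$ variables $b^t\xi\cdot X$ is within $b^{-\ell}$ of its conditional mean. Given $\floor{b^tX}$, this leaves $O_\Xi(b^{(d-k)\ell})$ possible values of $\floor{b^{t+\ell}X}$. Thus
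\[
\ell h_t\leq(d-k)\ell+O_\Xi(1)+d\eta b^{2\ell}\cdot d\ell .
\]
Take $\eta=\eps/(2d^2b^{2\ell})$.
\end{proof}

\begin{lemma}
\label{lem:digit}
For every $\eps>0$ there exists $\rho\in(0,1)$ with the following property. Let $Z$ be a finite sum of independent real random variables, each confined to an interval of length $\rho$. If $\Var Z\geq1/\rho$, then $H(\floor{bZ}\mid\floor Z)\geq1-\eps$.
\end{lemma}

\begin{proof}
Write $s^2=\Var Z$ and $p_a=\Prob(\floor{bZ}=a)$. Let $g_a$ be the corresponding probabilities for a Gaussian variable with the same mean and variance. The centered third absolute moments of the summands add up to at most $\rho s^2$. So the Berry--Esseen theorem \cite[XVI.5]{Feller} gives $p_a-g_a=O(\rho/s)$. Use this for the $O(bs\rho^{-1/2})$ values of $a$ with $|a/b-\E Z|\leq2s\rho^{-1/2}$, and use Chebyshev's inequality for the rest. We get $\sum_a|p_a-g_a|=O_b(\rho^{1/2})$. Since $\sum_a|g_{a+1}-g_a|=O(1/s)$, it follows that
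\[
\sum_a|p_{a+1}-p_a|=O_b(\rho^{1/2}).
\]
Therefore the conditional law of $\floor{bZ}$ given $\floor Z$ is, on average, within $O_b(\rho^{1/2})$ of the uniform law on its $b$ possible values. The lemma follows from the continuity of entropy.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{The upper bound}

We start by counting biased fractions.

\begin{definition}
Let $J$ be a finite set of nonnegative integers and let $0<c<1$. Given complex weights $(w_j)_{j\in J}$ with $|w_j|\leq1$, put
\[
\phi_w(z)=\frac1{\#J}\sum_{j\in J}w_je(b^jz).
\]
We let $M_q(J,c)$ be the maximum, over all choices of weights, of the number of residues $p$ modulo $q$ with $|\phi_w(p/q)|\geq c$. When $J=\{0,\ldots,Ln-1\}$, with $L$ and $n$ understood, we write simply $M_q(c)$.
\end{definition}

High moments of such sums are a standard tool; see e.g.\ \cite{BGK}. Averaging over $q$ by means of the divisor bound also appears in \cite{Yu,CVY}, where it is applied to the Fourier coefficients of the natural measure on $K$. Here we take a moment whose order is a small multiple of $n$, and an orbit whose length is a large multiple of $n$.

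\begin{proposition}
\label{prop:sieve}
Let $0<c<1$ and $0<\eps<1/2$. Let $L\geq4b$ be an integer such that
\[
\alpha:=\frac{2\log(1/c)}{\log(L/4)}<\eps .
\]
Then, with implied constants independent of $n$ and $J$,
\begin{itemize}
\item[(i)] $\sum_{q\leq b^n}M_q(c)\ll b^{(1+\eps)n}$;
\item[(ii)] $\sum_{q\leq b^n}M_q(J,c)\ll b^{(3/2+\eps)n}$ whenever $J\subset[0,Ln^2)$ and $\#J=Ln$.
\end{itemize}
\end{proposition}

\begin{proof}
In both cases $\#J=Ln$. Let $k=\lceil n/\log(L/4)\rceil$, so that $k\leq n$. Choose $j_1,\ldots,j_{2k}$ independently and uniformly from $J$, and let
\[
Y=b^{j_1}+\cdots+b^{j_k}-b^{j_{k+1}}-\cdots-b^{j_{2k}}.
\]
For any weights, orthogonality gives $\sum_{p\bmod q}|\phi_w(p/q)|^{2k}\leq q\,\Prob(q\mid Y)$. Hence
\begin{equation}
\label{eq:moment}
c^{2k}\sum_{q\leq b^n}M_q(J,c)\leq b^{2n}\,\Prob(Y=0)+b^n\max_{Y\neq0}\#\{q\leq b^n:q\mid Y\}.
\end{equation}

We claim that a given integer $y$ is the sum of at most $4^k$ multisets of $k$ powers of $b$. Given such a multiset, repeatedly merge $b$ equal powers into one. The process ends with the base $b$ expansion of $y$. Its history is an ordered forest with $k$ leaves, in which every other vertex has $b$ children, and whose roots are determined by $y$. The number of vertices is determined by $k$ and $y$, and is at most $2k$. The forest, and with it the multiset, can be recovered by listing the vertices in depth-first order and recording which ones are leaves. This proves the claim. It follows that
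\[
\Prob(Y=0)\leq\frac{4^kk!}{(Ln)^k}\leq(4/L)^k\leq b^{-n}.
\]

If $Y\neq0$ has $\omega$ distinct prime factors and $0<s<1$, then
\[
\#\{q\leq b^n:q\mid Y\}\leq b^{sn}\prod_{\substack{p\mid Y\\p\text{ prime}}}(1-p^{-s})^{-1}\leq b^{sn}\exp\big(O_s(\omega^{1-s})\big).
\]
In case (i) we have $\omega\ll n$, so the right-hand side is $b^{sn+o(n)}$ for every $s>0$. In case (ii) we have $\omega\ll n^2$, so the same holds for every $s>1/2$. Since $c^{-2k}\leq c^{-2}b^{\alpha n}$, both assertions follow from \eqref{eq:moment}.
\end{proof}

Next we produce biased fractions. Fix a finite set $\Xi\subset\Z^d$. Let $X$ be uniform on a nonempty set $B\subset[0,1)^d\cap q^{-1}\Z^d$, and write $\widehat X(\xi)=\E e(\xi\cdot X)$. Given $L$ and $n$, we call $B$ \emph{$\theta$-decorrelated} if the average of
\[
\big|\Cov\big(e(b^j\xi\cdot X),e(b^{j'}\xi'\cdot X)\big)\big|
\]
over $0\leq j,j'<2Ln$ and $\xi,\xi'\in\Xi$ is at most $\theta$. By Lemma \ref{lem:pin}, every nonempty set has a $\theta$-decorrelated subset whose relative size is bounded below in terms of $\theta$ alone.

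\begin{proposition}
\label{prop:transfer}
For every $\eps\in(0,1/2)$ there exists $\Lambda=\Lambda(\eps,\Xi,b)$ with the following property. Let $R\geq1$ be an integer, let $0<c<1$, and put $\theta=\eps c^2/(4R\,\#\Xi^2)$. Suppose that $q\leq b^n$ and that $B$ is $\theta$-decorrelated. Suppose also that $a_1,\ldots,a_R\in\{0,\ldots,n-1\}$ and $\xi_1,\ldots,\xi_R\in\Xi$ satisfy
\begin{equation}
\label{eq:bias}
\frac1{Ln}\sum_{0\leq j<Ln}\ \prod_{s=1}^R\big|\widehat X(b^{j+a_s}\xi_s)\big|\geq2c .
\end{equation}
Then
\[
\#\Big\{0\leq t<n:\sum_{s=1}^RV_{t+a_s}(\xi_s)\geq\Lambda\Big\}\leq\log M_q(c)+3\eps n+\Lambda .
\]
\end{proposition}

\begin{proof}
Let $X_1,\ldots,X_R$ be independent copies of $X$, and put
\[
Z=\sum_{s=1}^Rb^{a_s}\xi_s\cdot X_s\in q^{-1}\Z .
\]
We estimate the entropy of $Z$ modulo $1$ from above and from below.

Choose weights of modulus $1$ such that $w_j\E e(b^jZ)\geq0$ for all $j$. Then \eqref{eq:bias} says that $\E\phi_w(Z)\geq2c$. By independence, $\Cov(e(b^jZ),e(b^{j'}Z))$ is a difference of two products of $R$ numbers of modulus at most $1$. Comparing the products factor by factor bounds its modulus by
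\[
\sum_{s=1}^R\big|\Cov\big(e(b^{j+a_s}\xi_s\cdot X),e(b^{j'+a_s}\xi_s\cdot X)\big)\big| .
\]
For each $s$, the pairs $(j+a_s,\xi_s)$ with $0\leq j<Ln$ make up a proportion $1/(2\#\Xi)$ of the pairs in the definition of decorrelation. Thus $\Var\phi_w(Z)\leq4R\,\#\Xi^2\theta=\eps c^2$. So $|\phi_w(Z)|\geq c$ with probability at least $1-\eps$, and therefore
\begin{equation}
\label{eq:Zupper}
H(Z\bmod1)\leq1+\log M_q(c)+\eps n .
\end{equation}

Let $\rho$ be as in Lemma \ref{lem:digit}. Choose an integer $u\geq0$ such that $b^{-u}\|\xi\|_1\leq\rho$ for all $\xi\in\Xi$, and let
\[
\Lambda=b^{2u}\max(2/\rho,4/\eps)+u+1 .
\]
Let $G$ be the set whose size we wish to bound, and fix $t\in G$ with $t\geq u$. Condition on the vectors $\floor{b^{t+a_s}X_s}$, $1\leq s\leq R$. Then $b^{t-u}Z$ is a sum of independent variables, each confined to an interval of length $\rho$.

The conditional variance $W$ of $b^{t-u}Z$ is itself a sum of independent variables with values in $[0,1]$, so $\Var W\leq\E W$. Moreover,
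\[
\E W=b^{-2u}\sum_{s=1}^RV_{t+a_s}(\xi_s)\geq\max(2/\rho,4/\eps).
\]
By Chebyshev's inequality, $W\geq1/\rho$ with probability at least $1-\eps$. Since conditioning does not increase entropy, Lemma \ref{lem:digit} gives
\[
H\big(\floor{b^{t-u+1}Z}\bigm|\floor{b^{t-u}Z}\big)\geq(1-\eps)^2\geq1-2\eps .
\]
The first $t-u$ digits of $Z\bmod1$ are functions of $\floor{b^{t-u}Z}$. Hence the next digit has conditional entropy at least $1-2\eps$ given those digits. Summing over $t$ by the chain rule, we obtain
\[
H(Z\bmod1)\geq\#G-u-2\eps n .
\]
Comparison with \eqref{eq:Zupper} completes the proof.
\end{proof}

Let $A_q$ be the set of points of $[0,1)^d\cap q^{-1}\Z^d$ whose images in $\T^d$ lie within $b^{-(L+2)n}$ of $F$. If $b^{n-1}<T\leq b^n$ and $n\geq L+3$, then
\begin{equation}
\label{eq:reduce}
N_K(T,L+3)\ll\sum_{q\leq b^n}\#A_q .
\end{equation}

\begin{proof}[Proof of the upper bound]
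Fix $\eps\in(0,1/2)$. We choose the constants in the following order. Take $\Xi$ and $c_0$ from Lemma \ref{lem:fourier}, then $\ell$ and $\eta$ from Lemma \ref{lem:variance}, and then $\Lambda$ from Proposition \ref{prop:transfer}. Choose an integer $r\geq\max(4/\eps^2,2\Lambda/(\eps\eta))$, and put
\[
R=(d-m)r,\qquad c=\tfrac12(c_0/\#\Xi)^R .
\]
Let $\theta$ be as in Proposition \ref{prop:transfer}. Finally, let $L$ be large enough for Proposition \ref{prop:sieve}, and suppose that $b^{-n}\leq c_0$. Implied constants will not depend on $n$ or $q$.

Fix $q\leq b^n$ with $A_q\neq\emptyset$. Let $B\subset A_q$ be $\theta$-decorrelated with $\#B\gg\#A_q$, and let $X$ be uniform on $B$. Put
\[
S=\{0\leq t<n:h_t\geq m+\eps\},
\]
and let $\tau\geq0$ be the least integer with $\#(S\cap[\tau,n))\leq\eps n$. Since $X$ lies within $b^{-\tau}$ of $F$, we have $H_\tau\leq\delta\tau+O(1)$. So \eqref{eq:telescope} gives
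\begin{equation}
\label{eq:Aq}
\log\#A_q\leq\delta\tau+m(n-\tau)+(d+1)\eps n+O(1).
\end{equation}
We claim that
\begin{equation}
\label{eq:tau}
\tau\leq\log M_q(c)+4\eps n+O(1).
\end{equation}

To prove this, we first choose the shifts. Take $a_1,\ldots,a_r$ independently and uniformly from $\{0,\ldots,n-1\}$. If $0\leq t<\tau$, then $S$ has more than $\eps n$ elements in $[t,n)$, so $\Prob(t+a_s\in S)>\eps$. Call $t$ \emph{good} if $t+a_s\in S$ for at least $\eps r/2$ values of $s$. By Chebyshev's inequality, $t$ fails to be good with probability at most $4/(\eps r)\leq\eps$. We may therefore fix the shifts so that at least $\tau-\eps n$ values $t\in[0,\tau)$ are good.

Next we choose the frequencies. For $0\leq j<Ln$ and $1\leq s\leq r$, the random point $b^{j+a_s}X$ lies within $b^{-n}\leq c_0$ of $F$. By Lemma \ref{lem:fourier}, there are linearly independent vectors $\xi_{s,1},\ldots,\xi_{s,d-m}\in\Xi$ such that
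\[
\big|\widehat X(b^{j+a_s}\xi_{s,i})\big|\geq c_0\qquad(1\leq i\leq d-m).
\]
The array $(\xi_{s,i})$ depends on $j$, but it has at most $\#\Xi^R$ possible values. Fix a value that occurs for a proportion at least $\#\Xi^{-R}$ of the $j$. Then the $R$ pairs $(a_s,\xi_{s,i})$ satisfy \eqref{eq:bias}.

If $t+a_s\in S$, then Lemma \ref{lem:variance} shows that $V_{t+a_s}(\xi_{s,i})\geq\eta$ for some $i$. So every good $t$ satisfies
\[
\sum_{s,i}V_{t+a_s}(\xi_{s,i})\geq\eps r\eta/2\geq\Lambda .
\]
Proposition \ref{prop:transfer} now gives \eqref{eq:tau}.

We have $(\delta-1)\tau+m(n-\tau)\leq(\sigma-1)n$. Together with \eqref{eq:Aq} and \eqref{eq:tau}, this yields
\[
\#A_q\ll b^{(\sigma-1+(d+5)\eps)n}M_q(c).
\]
Summing over $q$ with Proposition \ref{prop:sieve}(i), and using \eqref{eq:reduce}, we get
\[
N_K(T,L+3)\ll T^{\sigma+(d+6)\eps}.
\]
As $\eps$ was arbitrary, this is the required bound.

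When $m=d-1$ we have $\sigma=d$, and there is a shorter argument with an explicit rate. For $x\in A_q$, apply Lemma \ref{lem:fourier} to the uniform measure on the orbit segment $(b^jx)_{0\leq j<Ln}$. It gives a nonzero $\xi\in\Xi$ with $|\phi_w(\xi\cdot x)|\geq c_0$, where all weights equal $1$. Each value of $\xi\cdot x$ modulo $1$ comes from $O(q^{d-1})$ points $x$. So $\#A_q\ll q^{d-1}M_q(c_0)$. Now $c_0$ depends only on $K$, and Proposition \ref{prop:sieve}(i) applies with $\eps=O(1/\log L)$.
\end{proof}

\begin{remark}
We used only that $F$ is closed, that $bF\subset F$, and the covering estimate for $F$. So the upper bound holds for every closed proper subset of $\T^d$ that is invariant under multiplication by $b$. In that setting $\delta$ is the upper box dimension and $m$ is defined as in Lemma \ref{lem:coset}. The only change is an additional term $\eps n$ in \eqref{eq:Aq}.
\end{remark}

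\subsection{The lower bound}

We need to know that a convex subset of maximal dimension can be chosen to be rational.

\begin{lemma}
\label{lem:flat}
The set $K$ contains a nonempty relatively open subset of an $m$-dimensional affine subspace defined over $\Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:coset}, there is a rational linear subspace $U$ of dimension $m$ such that
\[
E=\{z\in[0,1]^d:z+U\subset K+\Z^d\}
\]
is nonempty. We use the following fact from \cite{BRW}: if a subset of $\R^d$ is first-order definable from addition, order, the set $\Z$, and the base $b$ digits of real numbers, then the base $b$ expansions of its points are recognized by a B\"uchi automaton. This applies to $K$, and hence to $E$. A B\"uchi automaton that accepts some word accepts an eventually periodic word, so $E$ contains a rational point $z$. By Baire's theorem, some integer translate of $K$ contains a relatively open subset of $z+U$.
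\end{proof}

\begin{proof}[Proof of the lower bound]
Fix $a\in D$. The points of $K$ whose digits all equal $a$ after the first $i$ places are $(\#D)^i$ in number, and have height at most $b^{i+1}$. This gives $\gg T^\delta$ distinct points of height at most $T$. If $m\geq1$, Lemma \ref{lem:flat} gives $\gg T^{m+1}$ distinct points. If $m=0$, a single rational point gives $\gg T$ pairs $(\mathbf p,q)$, and this is needed only when $\delta<1$.
\end{proof}

\section{Intrinsic and ambient Diophantine approximation}
\label{sec:approx}

\subsection{Earlier results}
\label{sec:survey}

\begin{definition}
For $v\geq1$, let $W_K(v)$ be the set of $x\in K$ such that
\[
|x-r|<\hgt(r)^{-v}
\]
for infinitely many $r\in\Q^d$. Let $\Wint_K(v)$ be defined in the same way, with $r$ restricted to $K\cap\Q^d$.
\end{definition}

The pigeonhole argument of \cite{BFR} works in every dimension. It shows that each $x\in K\setminus\Q^d$ has infinitely many approximants $r\in K$ with
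\begin{equation}
\label{eq:dirichlet}
|x-r|\ll q^{-1}(\log q)^{-1/\delta},\qquad q=\hgt(r).
\end{equation}
The exponent $1$ in \eqref{eq:dirichlet} is optimal if $\Wint_K(v)$ omits some point of $K\setminus\Q^d$ for each $v>1$. For $d=1$, it is conjectured that these sets are even null for the natural measure on $K$. This is proved in \cite{CVY} for $v\geq2-\varrho$, for most sets with one missing digit.

For ambient approximation on the line, Bugeaud and Durand \cite{BD} conjectured that
\begin{equation}
\label{eq:BD}
\HD W_K(v)=\max\Big(\frac2v+\delta-1,\ \frac\delta v\Big)\qquad(v\geq2).
\end{equation}
They stated this for the middle-third set; the general form is in \cite{CVY}. There has been much progress on the first term for $v$ near $2$, and on its analogue in $\R^d$ \cite{Yu,CVY,Chen,HL1,HL2}. Part of it builds on the Khintchine theorem of B\'enard, He and Zhang \cite{BHZ}. For large $v$, the second term is a lower bound by \cite{LSV}, and the classical upper bound is $2\delta/v$ \cite{PV,Kristensen}. As far as we know, the constant $2\delta$ had previously been lowered only by small amounts.

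\subsection{Jarn\'ik-type theorems}

\begin{theorem}
\label{thm:jarnik}
Let $K$ be a missing-digit set.
\begin{itemize}
\item[(i)] If $\delta\geq m+1$, then $\HD\Wint_K(v)=\delta/v$ for all $v\geq1$. In particular, the exponent $1$ in \eqref{eq:dirichlet} is optimal.
\item[(ii)] If $1\leq\delta<m+1$, then $\HD\Wint_K(v)=(m+1)/v$ for all $v\geq1+1/m$.
\item[(iii)] If $\delta\geq1$, then $\lim_{v\to\infty}v\HD W_K(v)=\max(\delta,m+1)$.
\item[(iv)] If $d=1$, then for all large $v$,
\[
\frac\delta v\leq\HD W_K(v)\leq\frac{1+O(1/\log v)}{v}.
\]
\end{itemize}
\end{theorem}

In (ii) we have $m\geq1$ automatically. Part (iv) confirms \eqref{eq:BD} for large $v$ up to a factor $1/\delta+o(1)$. For the decimal set that omits one digit, this factor is less than $1.05$; the classical bound gives a factor $2$.

For the lower bounds we use a standard construction.

\begin{lemma}
\label{lem:moran}
Let $\emptyset\neq D'\subset D$, let $\delta'=\log\#D'$, and let $\lambda\geq1$. Let $(i_k)$ be a sequence of positive integers with $i_{k+1}/i_k\to\infty$. Consider the points of $K$ with an expansion in which $\omega_i\in D'$ whenever $i_k<i\leq\lambda i_k$ for some $k$. They form a set of Hausdorff dimension at least $(\delta+(\lambda-1)\delta')/\lambda$.
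\end{lemma}

\begin{proof}
Let $D_i$ be the set of digits permitted in place $i$, and choose the digits independently and uniformly. The resulting measure gives each ball of radius $b^{-t}$ mass $O(1/\prod_{i\leq t}\#D_i)$. The lower limit of $t^{-1}\sum_{i\leq t}\log\#D_i$ is $(\delta+(\lambda-1)\delta')/\lambda$. Now apply the mass distribution principle \cite[Chapter 4]{Falconer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jarnik}]
Suppose that, for each $T=2^k$, the relevant approximants of height in $(T/2,T]$ can be covered by $O(T^s)$ balls of radius $T^{-v}$. Then the Hausdorff--Cantelli lemma bounds the dimension of the approximable points by $s/v$. For $\Wint_K(v)$, the number of these approximants is at most $N_K(T,\infty)$. For $W_K(v)$, it is at most $N_K(T,v-1)$ when $T$ is large. All the upper bounds therefore follow from Theorem \ref{thm:main}.

Apply Lemma \ref{lem:moran} with $D'=\{a\}$ and $\lambda>v$. For each $k$, a point of the resulting set is within $O(b^{-\lambda i_k})$ of a rational point of $K$ of height at most $b^{i_k+1}$. So it belongs to $\Wint_K(v)$, unless it is itself rational. Letting $\lambda\to v$ gives $\HD\Wint_K(v)\geq\delta/v$; this is the lower bound of \cite{LSV}.

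Finally, suppose that $m\geq1$ and $v\geq1+1/m$. By Jarn\'ik's theorem \cite{Jarnik}, the $v$-approximable points in any nonempty open subset of $\R^m$ have dimension $(m+1)/v$. A rational affine map multiplies heights and distances by at most a constant. So Lemma \ref{lem:flat} gives $\HD\Wint_K(v)\geq(m+1)/v$. Since $\Wint_K(v)\subset W_K(v)$, all the lower bounds follow.
\end{proof}

\section{The Sierpi\'nski triangle}
\label{sec:triangle}

When $\delta<m+1$, Theorem \ref{thm:jarnik} does not decide whether the exponent in \eqref{eq:dirichlet} is optimal, because the convex subsets of $K$ dominate the count. For the Sierpi\'nski triangle we can count the remaining points separately.

In this section $b=d=2$ and $D=\{(0,0),(1,0),(0,1)\}$, so that $\delta=\log_23>3/2$. Put
\[
\zeta_1=(1,0),\qquad\zeta_2=(0,1),\qquad\zeta_3=(-1,-1).
\]
We call the numbers $\zeta_i\cdot x\in\T$ the three \emph{coordinates} of $x$. Any two of them determine $x$ modulo $\Z^2$. If $x\in K$, its coordinates have binary expansions such that, in each place, exactly one of the three digits is $1$. We call $x\in K$ an \emph{edge point} if one of its coordinates is a dyadic rational. These are the points on the sides of the triangles in the usual construction of $K$.

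\begin{theorem}
\label{thm:triangle}
Let $K$ be the Sierpi\'nski triangle.
\begin{itemize}
\item[(i)] The number of rational points of $K$ of height at most $T$ that are not edge points is $T^{\delta+o(1)}$.
\item[(ii)] We have
\[
\HD\Wint_K(v)=\begin{cases}\dfrac{\delta+(2-\delta)(v-1)}{v}&1\leq v\leq2,\\[2ex]\dfrac2v&v\geq2.\end{cases}
\]
In particular, the exponent $1$ in \eqref{eq:dirichlet} is optimal.
\item[(iii)] For all sufficiently large $v$, we have $\HD W_K(v)=2/v$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a small $\eps>0$. By the Erd\H os--Tur\'an inequality \cite[Chapter 2]{KN}, there are $g_0$ and $c_0\in(0,1)$ with the following property:
\begin{equation}
\label{eq:ET}
\nu([\tfrac12,1))\leq\tfrac12-\tfrac\eps4\quad\Longrightarrow\quad|\widehat\nu(g)|\geq c_0\ \text{ for some integer }1\leq g\leq g_0,
\end{equation}
for every probability measure $\nu$ on $\T$. Let $\Xi=\{g\zeta_i:1\leq g\leq g_0,\ 1\leq i\leq3\}$. Take $\ell$ large, $\eta$ from Lemma \ref{lem:variance}, and $\Lambda$ from Proposition \ref{prop:transfer}. Put $R=\lceil\Lambda/\eta\rceil$ and $c=c_0^R/2$, and let $\theta$ be as in Proposition \ref{prop:transfer}. Let $L$ be even and large enough for Proposition \ref{prop:sieve}. Define $A_q$ as before, and let $n$ be large.

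In Steps 1 and 2, the integer $q\leq2^n$ is odd. Call a fraction $z\in\T$ with odd denominator \emph{sparse} if, among its first $Ln$ binary digits, some block of $2n$ consecutive digits contains at most $\eps n$ ones. In particular, $0$ is sparse. Call a point of $A_q$ sparse if one of its coordinates is.

\medskip\noindent\textbf{Step 1: Points that are not sparse.}
Let $x\in A_q$ be such a point. Its coordinates are nonzero, so their orbits under doubling stay at distance at least $1/(2q)$ from $0$ and $1/2$. Hence their first $Ln$ digits agree with those of a nearby point of $K$. Exactly one of the three digits in each of these places is therefore $1$.

Let $B$ be a $\theta$-decorrelated set of points of $A_q$ that are not sparse, containing a proportion $\gg1$ of them. Let $X$ be uniform on $B$. Consider the expected frequencies of ones among the first $Ln$ digits of its three coordinates. They sum to $1$ and each is at least $\eps/2$, so two of them are at most $1/2-\eps/4$. By \eqref{eq:ET}, there are linearly independent $\xi,\xi'\in\Xi$ such that
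\[
\frac1{Ln}\sum_{0\leq j<Ln}|\widehat X(2^j\xi)|\geq c_0,
\]
and likewise for $\xi'$. By Jensen's inequality, $R$ copies of the pair $(0,\xi)$ satisfy \eqref{eq:bias}. So Proposition \ref{prop:transfer} gives
\[
\#\{0\leq t<n:V_t(\xi)\geq\eta\}\leq\log M_q(c)+3\eps n+\Lambda,
\]
and likewise for $\xi'$.

For $t<n$, let $k_t\in\{0,1,2\}$ count how many of $V_t(\xi)$ and $V_t(\xi')$ are at least $\eta$. Lemma \ref{lem:variance} gives $h_t\leq k_t+\eps$. We also have $h_t\leq\delta+\eps$, since $2^tX$ lies within $2^{-\ell}$ of $F$ and $\ell$ is large. Because $\delta\geq3/2$, in all three cases
\[
h_t\leq\delta-1+k_t/2+\eps .
\]
Now \eqref{eq:telescope} with $\tau=0$ gives $\#B\ll2^{(\delta-1+4\eps)n}M_q(c)$. By Proposition \ref{prop:sieve}(i), the number of pairs $(q,x)$ with $x$ not sparse is $O(2^{(\delta+5\eps)n})$.

\medskip\noindent\textbf{Step 2: Sparse points.}
Let $z$ be a sparse fraction whose denominator lies in $[2^{k-1},2^k)$, where $k\leq n$. Subdividing its sparse block, we find a block of $2k$ digits with at most $2\eps k$ ones. Distinct fractions with denominators less than $2^k$ differ by more than $2^{-2k}$, and doubling is injective on fractions with odd denominator. So this block and its position determine $z$. Hence there are at most
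\begin{equation}
\label{eq:sparse}
Ln\,2^{\eps'k}
\end{equation}
such fractions, where $\eps'=-2\eps\log\eps-2(1-\eps)\log(1-\eps)$ tends to $0$ with $\eps$.

A given $z$ is a coordinate of $x$ for $O(4^n/2^k)$ pairs $(q,x)$, because $q$ must be a multiple of its denominator. So the number of pairs $(q,x)$ with $x$ sparse is $O(n^24^n)$.

We can do better if $x$ lies in $K$ and is not an edge point. Its sparse coordinate $z$ is then nonzero, so any $n$ consecutive digits of $z$ include a $1$. Fix $z$, and choose a set $J\subset[0,Ln^2)$ of $Ln$ integers $j$ for which the digit of $z$ in place $j+1$ is $1$. Let $p/q$ be another coordinate of $x$. Its digits in these places are $0$, so the fractional part of $2^jp/q$ is less than $1/2$ for all $j\in J$. By \eqref{eq:ET}, there are at most $g_0^2M_q(J,c_0)$ possibilities for $p$ modulo $q$. By Proposition \ref{prop:sieve}(ii) and \eqref{eq:sparse}, the number of these pairs $(q,x)$ is
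\[
O\big(n^22^{(3/2+\eps+\eps')n}\big)=O(2^{\delta n}).
\]

\medskip\noindent\textbf{Step 3: Proof of (i) and (iii).}
Write a general $q\leq2^n$ as $2^iq'$ with $q'$ odd. Multiplication by $2^i$ modulo $1$ sends $A_q$ into the set $A_{q'}$ defined with $n-i$ in place of $n$. Each point has $O(3^i)$ preimages in $A_q$. The map also preserves the property of lying in $K$ without being an edge point. Multiplying the bounds of Steps 1 and 2 by $3^i$ and summing over $i$, we obtain the bound $O(T^{\delta+5\eps})$ in (i), as well as
\[
N_K(T,L+3)\ll T^2(\log T)^2 .
\]
The latter gives the upper bound in (iii) for $v\geq L+4$, as in the proof of Theorem \ref{thm:jarnik}. The lower bound in (iii) is Theorem \ref{thm:jarnik}(ii). For the lower bound in (i), follow an arbitrary word of length $i$ by a tail that cycles through the three digits. This gives $3^i$ points of height at most $7\cdot2^i$, and none of them is an edge point.

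\medskip\noindent\textbf{Step 4: Proof of (ii).}
The cases $v=1$ and $v\geq2$ follow from \eqref{eq:dirichlet} and Theorem \ref{thm:jarnik}(ii). So suppose that $1<v<2$, and put $s=\delta+(2-\delta)(v-1)$.

Let $r$ be an edge point of height at most $T$, and let $i\geq0$ be least such that $2^ir$ has a coordinate equal to $0$. Then $2^i$ divides $\hgt(r)$, and $2^ir$ has height at most $T/2^i$. The points $r$ with a given $i$ therefore number $O(3^iT^24^{-i})$, and they lie on $O(3^i)$ segments of length at most $2^{-i}$. Hence all of these edge points can be covered by
\[
\ll\sum_{2^i\leq T}3^i\min\big(T^24^{-i},\,T^v2^{-i}\big)\ll T^s
\]
balls of radius $T^{-v}$; the largest terms occur near $2^i=T^{2-v}$. By (i), the other rational points of $K$ number $T^{\delta+o(1)}\ll T^s$. Thus $\HD\Wint_K(v)\leq s/v$.

For the reverse inequality, apply Lemma \ref{lem:moran} with $D'=\{(0,0),(1,0)\}$ and $\lambda=v/(2-v)$. The resulting set has dimension at least $(\delta+\lambda-1)/\lambda=s/v$. Let $x$ be a point of this set, let $i=i_k$, and put $Q=2^{(\lambda-1)i/2}$. Then $x=2^{-i}(w+y)$, where $w\in\Z^2$ encodes the first $i$ digits of $x$, and $y=(y_1,y_2)\in K$ satisfies $y_2\ll Q^{-2}$. By Dirichlet's theorem there is $p/q\in[0,1]$ with $q\leq Q$ and $|y_1-p/q|\leq1/(qQ)$. The point
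\[
r=2^{-i}\big(w+(p/q,0)\big)
\]
lies in $K$ and has height at most $2^iq$. Since $Q=(2^iQ)^{v-1}\geq(2^iq)^{v-1}$, we get
\[
|x-r|\ll\frac1{2^iqQ}\leq(2^iq)^{-v}.
\]
So if $x\notin\Q^2$, then $x\in\Wint_K(v')$ for every $v'<v$. As $s/v$ is a continuous function of $v$, the lower bound follows.
\end{proof}

\end{document}
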